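\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{amsthm}
\usepackage{microtype}
\usepackage[margin=1.12in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Om}{\Omega}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\SN}{\mathbb S^N}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,d}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title{A Sharp Bound for the First Positive Neumann Eigenvalue\\
on Spheres up to Half Volume\\
and Star-Shaped Counterexamples Beyond It}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

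\maketitle

\begin{abstract}
\noindent Let $\Om$ be a Lipschitz domain in the unit sphere $\Sn$, $n\ge2$, and let $B$ be a geodesic ball of equal volume. We prove that the first positive Neumann eigenvalue satisfies
\[
 \mu_2(\Om)\le\mu_2(B)\qquad\text{whenever}\qquad|\Om|\le\tfrac12|\Sn|,
\]
with equality only for geodesic balls. Nothing is assumed about the topology or the position of $\Om$. This settles the half-volume form of Conjecture~1.3 of Langford--Laugesen, which was left open by Bucur--Laugesen--Martinet--Nahon and by Hu--Liu--Wu--Zou.

The fraction $1/2$ is the largest one valid in all dimensions. For each $n\ge3$ we give an explicit $m_n<1$, with $m_n=\frac12+\frac1{2n}+O(n^{-2})$, such that every volume fraction in $[m_n,1)$ is attained by a smooth star-shaped domain with $\mu_2(\Om)>\mu_2(B)$.
\end{abstract}

\section{Introduction}

Let $\Om$ be a connected open set with Lipschitz boundary in the unit sphere $\Sn\subset\R^{n+1}$, $n\ge2$. We write $\nabla$ and $\Delta$ for the gradient and the Laplace--Beltrami operator of the round metric, and $|\Om|$ for the volume. The Neumann problem
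\[
 \begin{cases}
  -\Delta u=\mu u&\text{in }\Om,\\
  \partial_\nu u=0&\text{on }\partial\Om,
 \end{cases}
\]
taken in its weak form, has eigenvalues $0=\mu_1(\Om)<\mu_2(\Om)\le\mu_3(\Om)\le\cdots$, and
\begin{equation}\label{eq:rayleigh}
 \mu_2(\Om)=\inf\left\{\frac{\int_\Om|\nabla u|^2}{\int_\Om u^2}:
 0\ne u\in H^1(\Om),\ \int_\Om u=0\right\}.
\end{equation}
In Euclidean space, balls maximize $\mu_2$ at given volume, by the work of Szeg\H{o} \cite{Szego} and Weinberger \cite{Weinberger}. The spherical analogue is the comparison
\begin{equation}\label{eq:comparison}
 \mu_2(\Om)\le\mu_2(B),\qquad B\subset\Sn\text{ a geodesic ball},\quad|B|=|\Om|.
\end{equation}

Ashbaugh--Benguria \cite{AB} proved \eqref{eq:comparison} for domains contained in a hemisphere. For smooth domains in an open hemisphere, You--Zhang \cite{YZ} strengthened this to a bound for the harmonic mean of $\mu_2,\dots,\mu_{n+1}$. Bucur--Martinet--Nahon \cite{BMN} showed that \eqref{eq:comparison} holds as soon as $\Om$ is disjoint from a geodesic ball of volume $|\Om|$, or from an isometric copy of itself.

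When $n=2$, these restrictions on position can be exchanged for simple connectedness. Bandle \cite{Bandle} treated areas up to one half of the sphere, Langford--Laugesen \cite{LL} reached the fraction $16/17$, and Provenzano--Savo \cite{PS} covered all areas. The corresponding harmonic-mean inequality is due to Chen--Yang \cite{CY} for smooth surfaces and to Hu--Liu--Wu--Zou \cite[Theorem~1.1]{HLWZ} for Lipschitz surfaces.

Langford--Laugesen \cite[Conjecture~1.3]{LL} conjectured \eqref{eq:comparison} for all domains. This fails at large volume. On $\mathbb S^2$, Bucur--Laugesen--Martinet--Nahon \cite{BLMN} obtained counterexamples with four holes for area fractions above about $0.81$, and Provenzano--Savo \cite{PS} obtained annular ones. For $n\ge3$, Hu--Liu--Wu--Zou \cite[Theorem~1.3]{HLWZ} obtained a simply connected counterexample by cutting $2n$ holes in a cap of radius close to $\pi$. All these domains occupy more than half of the sphere, so they do not affect the weaker statement also suggested in \cite{LL}.

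\smallskip
\noindent\textbf{Problem (Volume up to one half).} Does \eqref{eq:comparison} hold for every domain with $|\Om|\le|\Sn|/2$?
\smallskip

For $n=2$ this is the first open problem listed in \cite{BLMN}, and it is recorded as open in \cite{HLWZ}. There is a known obstacle. Weinberger's mass transplantation argument applies equally to densities with values in $[0,1]$, and the computations in \cite{BMN,Martinet} indicate that the comparison is false for some densities of mass less than $|\mathbb S^2|/2$. A proof should therefore distinguish sets from densities.

Our first result answers the problem affirmatively in every dimension.

\begin{theorem}\label{thm:main}
Let $n\ge2$, let $\Om\subset\Sn$ be a Lipschitz domain with $|\Om|\le|\Sn|/2$, and let $B$ be a geodesic ball with $|B|=|\Om|$. Then
\[
 \mu_2(\Om)\le\mu_2(B).
\]
Equality holds if and only if $\Om$ is a geodesic ball.
\end{theorem}

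The proof adds to a trial map of Weinberger type the gradient of the Green potential of $\Om$ itself. The idea of correcting a linear field in this way comes from the Hashin--Shtrikman bounds for composite materials \cite{HS}; see \cite{CS} for a recent use of such bounds in a different spectral problem. The correction lowers the energy by an amount that can be computed because $\chi_\Om^2=\chi_\Om$. Its effect on the mass and on the centering condition is controlled by the rearrangement inequality of Baernstein--Taylor \cite{BT}.

Our second result concerns the other side of the threshold. Put
\begin{equation}\label{eq:mn}
 m_3=\frac{19}{20},\qquad
 m_n=\frac12+\frac1{n-3+\sqrt{(n-3)^2+4}}\quad(n\ge4).
\end{equation}

\begin{theorem}\label{thm:counter}
Let $n\ge3$ and $m_n\le m<1$. There is a smooth function $\mathcal R:\mathbb S^{n-1}\to(0,\pi)$ such that the star-shaped domain $\Om=\{r<\mathcal R(\theta)\}\subset\Sn$, written in geodesic polar coordinates, satisfies
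\[
 |\Om|=m|\Sn|,\qquad\mu_2(\Om)>\mu_2(B),
\]
where $B$ is a geodesic ball of the same volume. In particular, $\sum_{j=2}^{n+1}\mu_j(\Om)^{-1}<n/\mu_2(B)$.
\end{theorem}

This strengthens \cite[Theorem~1.3]{HLWZ} in two ways: the domain is diffeomorphic to a ball, and its volume can be prescribed in an explicit interval. Since $m_n\to1/2$, the two theorems have the following consequence.

\begin{corollary}\label{cor:threshold}
Let $0<m<1$. The comparison \eqref{eq:comparison} holds for all $n\ge2$ and all Lipschitz domains of volume $m|\Sn|$ if and only if $m\le1/2$.
\end{corollary}

The domains in Theorem~\ref{thm:counter} are obtained by prolonging a hemisphere along a finely perforated set of meridians. Atar--Burdzy \cite{AtB} used star-shaped domains of this type in $\R^3$ for the hot spots problem. Here the perforation is the coated-ball arrangement of \cite{HS}. We do not determine the exact threshold in a fixed dimension, nor whether Theorem~\ref{thm:main} extends to the harmonic mean of $\mu_2,\dots,\mu_{n+1}$.

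Section~\ref{sec:prelim} contains the estimates for cap eigenfunctions and Green potentials. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:counter} in Section~\ref{sec:counter}.

\section{Cap eigenfunctions and Green potentials}\label{sec:prelim}

An integral without a specified domain is taken over $\Sn$. We denote the position vector by $x$ and regard tangent vectors as elements of $\R^{n+1}$. For maps $V,W$ with values in $\R^{n+1}$, set
\[
 \nabla V:\nabla W=\sum_{i=1}^{n+1}\nabla V_i\cdot\nabla W_i,\qquad
 |\nabla V|^2=\nabla V:\nabla V,\qquad
 \Div V=\nabla x:\nabla V.
\]
Thus $|\nabla x|^2=n$, $\Div\nabla u=\Delta u$, and $\Div(ux)=nu$.

Given a pole $e\in\Sn$, write $x=\sin r\,\theta+te$, where $t=x\cdot e=\cos r$ and $\theta$ is a unit vector orthogonal to $e$. Throughout Sections~\ref{sec:prelim} and \ref{sec:main} we fix $0<m\le1/2$ and let $B=\{r<R\}$ be the cap of volume $m|\Sn|$ centered at $e$. Put
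\[
 c=\cos R\ge0,\qquad\mu=\mu_2(B),\qquad\gamma=\mu-n+2.
\]
The eigenspace of $\mu$ is spanned by the components of $F=f(r)\theta$, where $f/\sin r$ is smooth and positive on $[0,R]$ and
\begin{equation}\label{eq:ode}
 f''+(n-1)\cot r\,f'+\Bigl(\mu-\frac{n-1}{\sin^2r}\Bigr)f=0,\qquad f'(R)=0;
\end{equation}
see \cite{AB}. We normalize by $f(R)=\sin R$ and define
\begin{equation}\label{eq:P}
 P=x-F-ce\quad\text{in }B,\qquad P=0\quad\text{in }\Sn\setminus B.
\end{equation}
The map $P$ is Lipschitz on $\Sn$, and $P\cdot e=(t-c)_+$.

\begin{lemma}\label{lem:cap}
We have $\mu\ge n$, and hence $\gamma\ge2$. Moreover,
\begin{equation}\label{eq:cap}
 \Div P-1-\mu\,x\cdot P+\mu c(t-c)\le-\Bigl(\mu+\frac\gamma2\Bigr)|P|^2\qquad\text{in }B.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: The radial profile.}
The function $h=f/\sin r$ satisfies
\[
 (\sin^{n+1}r\,h')'=-(\mu-n)\sin^{n+1}r\,h,\qquad h(R)=1,\quad h'(R)=-\cot R\le0.
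\]
Integration over $(0,R)$ gives $\mu\ge n$. Integration over $(0,r)$ then gives $h'\le0$, so $h\ge1$. The function $z=-h'/h\ge0$ solves $z'=\mu-n+z^2-(n+1)z\cot r$. Differentiating this equation yields
\[
 (h^2\sin^{n+1}r\,z')'=(n+1)h^2\sin^{n-1}r\,z\ge0.
\]
Hence $z'\ge0$ and $z\le z(R)=\cot R$. Since $f'/f=\cot r-z$, it follows that
\begin{equation}\label{eq:profile}
 f'\ge0,\qquad\sin r\le f\le\sin R,\qquad fz\le c.
\end{equation}
Using $(1/h)'=z/h$ and \eqref{eq:profile}, we obtain
\begin{equation}\label{eq:profile2}
 f(r)\bigl(f(r)-\sin r\bigr)=f(r)^2\int_r^R\frac{z(s)}{h(s)}\dd s
 \le\int_r^Rf(s)z(s)\sin s\dd s\le c(t-c).
\end{equation}

\emph{Step 2: The pointwise estimate.}
In $B$ we have $x\cdot P=1-f\sin r-ct$ and $|P|^2=1+c^2+f^2-2f\sin r-2ct$. Therefore
\begin{align}
 x\cdot P-c(t-c)&=|P|^2-f(f-\sin r),\label{eq:id1}\\
 \sin^2R-f^2-|P|^2&=2\bigl[c(t-c)-f(f-\sin r)\bigr]\ge0,\label{eq:id2}
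\end{align}
where the inequality is \eqref{eq:profile2}. By \eqref{eq:id1}, the left side of \eqref{eq:cap} equals $-H-\mu|P|^2$, with
\[
 H=\Div F-(n-1)-\mu f(f-\sin r),\qquad
 \Div F=f'\cos r+\frac{(n-1)f}{\sin r}.
\]
Note that $H(R)=0$. Equation~\eqref{eq:ode} gives $(\Div F)'=(n-2)f'\sin r-\mu f\cos r$. Hence, by \eqref{eq:profile},
\[
 H'=-f'\bigl[2\mu f-(\mu+n-2)\sin r\bigr]\le-\gamma ff'.
\]
Integrating from $r$ to $R$ and using \eqref{eq:id2}, we find $H\ge\frac\gamma2(\sin^2R-f^2)\ge\frac\gamma2|P|^2$.
\end{proof}

For a measurable set $A$ with $|A|=|B|$, let $w_A$ be the solution of
\[
 -\Delta w_A=\chi_A-m\quad\text{on }\Sn,\qquad\int w_A=0.
\]
By elliptic regularity, $w_A\in H^2(\Sn)\cap C^1(\Sn)$. We have $w_A(x)=\int_AG(x\cdot y)\dd y$, where $G$ is the mean-zero Green kernel of the sphere. Integrating its radial equation $((1-s^2)^{n/2}G')'=(1-s^2)^{n/2-1}/|\Sn|$ gives
\begin{equation}\label{eq:green}
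 G'(s)=\frac{J(-s)}{|\Sn|},\qquad
 J(t):=(1-t^2)^{-n/2}\int_t^1(1-s^2)^{n/2-1}\dd s.
\end{equation}
In particular, $G$ is increasing and bounded below.

For $\varphi\ge0$, let $\varphi^*$ denote the nondecreasing function of $t$ that is equimeasurable with $\varphi$ on $\Sn$. We use the following known result.

\begin{proposition}[{\cite[Theorem~2]{BT}}]\label{prop:BT}
If $\varphi,\psi\ge0$ are bounded and measurable, and $k\ge0$ is nondecreasing on $(-1,1)$, then
\[
 \iint\varphi(x)\psi(y)k(x\cdot y)\dd x\dd y
 \le\iint\varphi^*(x)\psi^*(y)k(x\cdot y)\dd x\dd y.
\]
\end{proposition}

The case of unbounded $k$ follows from the bounded case by monotone convergence.

\begin{lemma}\label{lem:rearrangement}
If $|A|=|B|$, then
\[
 \int_Aw_A\le\int_Bw_B,\qquad
 \int_A\nabla t\cdot\nabla w_A\le\int_B\nabla t\cdot\nabla w_B.
\]
\end{lemma}

\begin{proof}
The first inequality is Proposition~\ref{prop:BT} with $\varphi=\psi=\chi_A$ and $k=G-\inf G$. For the second, write $s=x\cdot y$. Then
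\[
 \nabla t(x)\cdot\nabla_xG(x\cdot y)=G'(s)\bigl(t(y)-s\,t(x)\bigr).
\]
This expression is $O(|x-y|^{1-n})$, so it is absolutely integrable. Symmetrizing in $x$ and $y$ gives
\begin{equation}\label{eq:kernel}
 \int_A\nabla t\cdot\nabla w_A=\iint_{A\times A}t(x)\,k(x\cdot y)\dd x\dd y,
 \qquad k(s)=(1-s)G'(s).
\end{equation}
By \eqref{eq:green} and the substitution $1+u=(1+s)v$,
\[
 |\Sn|\,k(s)=\frac1{1+s}\int_{-1}^s\Bigl(\frac{1-u^2}{1-s^2}\Bigr)^{n/2-1}\dd u
 =\int_0^1\Bigl(v^2+\frac{2v(1-v)}{1-s}\Bigr)^{n/2-1}\dd v.
\]
Thus $k$ is positive and nondecreasing. The rearrangement $(t_+\chi_A)^*$ is at most $t_+$ and vanishes outside $B$. As $t\ge0$ on $B$, it is at most $t\chi_B$. Now replace $t(x)$ by $t_+(x)$ in \eqref{eq:kernel}, apply Proposition~\ref{prop:BT} with $\varphi=t_+\chi_A$ and $\psi=\chi_A$, and use \eqref{eq:kernel} for $B$.
\end{proof}

The next lemma is used both to center the trial map and to estimate its energy.

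\begin{lemma}\label{lem:moment}
If $|A|=|B|$ and $\zeta=w_B-w_A$, then
\begin{equation}\label{eq:moment}
 \int_A\bigl[(c-t)_++\nabla t\cdot\nabla\zeta\bigr]\ge\frac12\int|\nabla\zeta|^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $(c-t)_+$ vanishes on $B$ and $\int_Bw_A=\int_Aw_B$, Lemma~\ref{lem:rearrangement} gives
\begin{gather*}
 \int_A\bigl[(c-t)_++\nabla t\cdot\nabla\zeta\bigr]
 \ge\int(\chi_A-\chi_B)\bigl[(c-t)_++\nabla t\cdot\nabla w_B\bigr],\\
 \int|\nabla\zeta|^2=\int_Bw_B-2\int_Aw_B+\int_Aw_A\le-2\int(\chi_A-\chi_B)w_B.
\end{gather*}
Write $w_B=w(t)$. It suffices to prove that $\int(\chi_A-\chi_B)q\ge0$, where
\[
 q(t)=(c-t)_++(1-t^2)w'(t)+w(t).
\]
This holds if $q$ is nonincreasing, for then $(\chi_A-\chi_B)(q-q(c))\ge0$ pointwise.

From $(1-t^2)w''-ntw'=m-\chi_{(c,1)}$ we obtain
\begin{gather}
 q'=-(1-m)+\bigl(1+(n-2)t\bigr)w'\qquad(t\ne c),\label{eq:qprime}\\
 (1-t^2)^{n/2}w'(t)=\int_t^1\bigl(\chi_{(c,1)}(s)-m\bigr)(1-s^2)^{n/2-1}\dd s.\notag
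\end{gather}
The last integral vanishes at $t=-1$. Hence $w'=mJ(-t)$ for $t\le c$ and $w'=(1-m)J(t)$ for $t\ge c$, while $w'\le(1-m)J(t)$ for all $t$. Because $m\le1-m$ and $c\ge0$, we conclude that
\begin{equation}\label{eq:wprime}
 0<w'(t)\le(1-m)J(|t|),\qquad-1<t<1.
\end{equation}
Finally, for $0\le s<1$,
\[
 -\frac d{ds}\,\frac{(1-s^2)^{n/2}}{1+(n-1)s}
 =(1-s^2)^{n/2-1}\left[1+\frac{(n-2)(1-s)}{(1+(n-1)s)^2}\right]
 \ge(1-s^2)^{n/2-1}.
\]
Integration over $(|t|,1)$ gives $J(|t|)\le1/(1+(n-1)|t|)$. Together with \eqref{eq:qprime} and \eqref{eq:wprime}, this shows that $q'\le0$.
\end{proof}

\section{The half-volume inequality and equality rigidity}\label{sec:main}

This section proves Theorem~\ref{thm:main}. Let $|\Om|=m|\Sn|$ with $m\le1/2$. Our trial maps are indexed by the points $p\in\R^{n+1}$ with $|p|\le1+c$. Write
\[
 p=|p|e,\qquad\tau=\min\{|p|,1\},\qquad\beta=(|p|-1)_+,
\]
with an arbitrary pole $e$ when $p=0$. We shall repeatedly use that $\tau=1$ whenever $\beta>0$. Let $B$, $t$ and $P$ be associated with the pole $e$, and define
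\begin{equation}\label{eq:trial}
 Y=x-\tau P-\beta e,\qquad\zeta=\tau w_B-w_\Om,\qquad E=B\setminus\Om.
\end{equation}
Then $\int\zeta=0$ and $\Delta\zeta=\chi_\Om-\tau\chi_B-(1-\tau)m$. Squaring and using $\chi_\Om^2=\chi_\Om$, we find
\begin{equation}\label{eq:set}
 \int(\Delta\zeta)^2=2\tau|E|+(1-\tau)^2(1-m)|B|.
\end{equation}

\begin{lemma}\label{lem:center}
There is a point $p$ with $|p|\le1+c$ for which $\int_\Om(Y-\nabla\zeta)=0$.
\end{lemma}

\begin{proof}
Let $M(p)=\int_\Om(Y-\nabla\zeta)\in\R^{n+1}$. The maps $P$ and $\nabla w_B$ are rotations of fixed continuous maps, and they enter with the factor $\tau$. Hence $M$ is well defined and continuous, also at $p=0$. If $|p|=1+c$, then $\tau=1$, $\beta=c$ and $Y\cdot e=-(c-t)_+$. Lemma~\ref{lem:moment} gives
\[
 M(p)\cdot e=-\int_\Om\bigl[(c-t)_++\nabla t\cdot\nabla\zeta\bigr]\le0.
\]
By Brouwer's theorem, $M$ has a zero in the closed ball.
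\end{proof}

For the energy estimate we add a normal component to the correction $\nabla\zeta$.

\begin{proposition}\label{prop:energy}
Let $\lambda=2/5$ and $Z=\nabla\zeta+\lambda\zeta x\in H^1(\Sn;\R^{n+1})$. For every $|p|\le1+c$,
\begin{equation}\label{eq:energy}
 \mathcal Q:=\int_\Om\Bigl[|\nabla(Y-Z)|^2-\mu\bigl(|Y|^2-2Y\cdot Z\bigr)\Bigr]
 \le-\frac1{25}\int|\nabla\zeta|^2.
\end{equation}
\end{proposition}

\begin{proof}
Put $\mathcal E=\int|\nabla\zeta|^2$. Since $\zeta$ has mean zero,
\begin{equation}\label{eq:poincare}
 \int\zeta^2\le\mathcal E/n.
\end{equation}

\emph{Step 1: Passing to the whole sphere.}
With $V=\tau P+Z$ we have $|\nabla(Y-Z)|^2=n-2\Div V+|\nabla V|^2$. We bound the integral of $|\nabla V|^2$ over $\Om$ by its integral over $\Sn$. This gives
\begin{equation}\label{eq:split}
 \mathcal Q\le I_0+I_1+\int|\nabla Z|^2,
\end{equation}
where
\begin{align*}
 I_0&=\int_\Om\bigl(n-2\tau\Div P-\mu|Y|^2\bigr)+\tau^2\int_B|\nabla P|^2,\\
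 I_1&=-2\int_\Om\bigl(\Div Z-\mu Y\cdot Z\bigr)+2\tau\int_B\nabla P:\nabla Z.
\end{align*}

\emph{Step 2: The terms without $Z$.}
Since $\beta\tau=\beta$,
\[
 |Y|^2=|x-\tau P|^2-2\beta c+\beta^2+2\beta(c-t)_+.
\]
The function $\Psi=n-2\tau\Div P-\mu|x-\tau P|^2$ equals $n-\mu$ outside $B$, and $|\Om\setminus B|=|E|$. Thus $\int_\Om\Psi=\int_B\Psi+\int_E(n-\mu-\Psi)$. Writing $Q_B(W)=\int_B(|\nabla W|^2-\mu|W|^2)$, we obtain
\begin{align*}
 I_0={}&Q_B(x-\tau P)+\mu(2\beta c-\beta^2)|B|-2\mu\beta\int_\Om(c-t)_+\\
 &+\int_E\bigl[2\tau(\Div P-\mu\,x\cdot P)+\mu\tau^2|P|^2\bigr].
\end{align*}
In $B$ we have $x-\tau P=(1-\tau)x+\tau ce+\tau F$. The components of $F$ are Neumann eigenfunctions with eigenvalue $\mu$, so the term $\tau F$ does not affect $Q_B$. Since $\mu\ge n$ and $t\ge c\ge0$ in $B$,
\[
 Q_B(x-\tau P)=(1-\tau)^2(n-\mu)|B|-2\mu\tau(1-\tau)c\int_Bt-\mu\tau^2c^2|B|
 \le-\mu\tau^2c^2|B|.
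\]
Consequently,
\begin{equation}\label{eq:I0}
\begin{split}
 I_0\le{}&-\mu(\tau c-\beta)^2|B|-2\mu\beta\int_\Om(c-t)_+\\
 &+\int_E\bigl[2\tau(\Div P-\mu\,x\cdot P)+\mu\tau^2|P|^2\bigr].
\end{split}
\end{equation}

\emph{Step 3: The terms containing $Z$.}
The weak eigenvalue equation for $F=x-P-ce$ reads
\[
 \int_B\nabla P:\nabla Z=\int_B\bigl[\Div Z-\mu(x-P-ce)\cdot Z\bigr].
\]
As $P$ vanishes outside $B$, it follows that
\begin{equation}\label{eq:I1}
\begin{split}
 I_1={}&-2\int(\chi_\Om-\tau\chi_B)(\Div Z-\mu\,x\cdot Z)+2\mu\tau\int_EP\cdot Z\\
 &+2\mu\int(\tau c\chi_B-\beta\chi_\Om)\,e\cdot Z.
\end{split}
\end{equation}
The function $\Div Z-\mu\,x\cdot Z=\Delta\zeta-\lambda(\mu-n)\zeta$ has mean zero, and $\chi_\Om-\tau\chi_B$ differs from $\Delta\zeta$ by a constant. The first term in \eqref{eq:I1} is therefore
\[
 -2\int(\Delta\zeta)^2-2\lambda(\mu-n)\mathcal E.
\]
The derivative of $Z$ along a tangent vector $v$ is $\nabla^2\zeta(v)+\lambda\zeta v-(1-\lambda)(\partial_v\zeta)x$, where $\nabla^2\zeta$ is the covariant Hessian. Bochner's formula $\int|\nabla^2\zeta|^2=\int(\Delta\zeta)^2-(n-1)\mathcal E$ holds on $H^2(\Sn)$ by density. With \eqref{eq:poincare}, it gives
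\begin{align*}
 \int|\nabla Z|^2&=\int(\Delta\zeta)^2-(n-1)\mathcal E-2\lambda\mathcal E
 +n\lambda^2\int\zeta^2+(1-\lambda)^2\mathcal E\\
 &\le\int(\Delta\zeta)^2-(n-2+4\lambda-2\lambda^2)\mathcal E.
\end{align*}
By \eqref{eq:set}, the sum of $\int|\nabla Z|^2$ and the first term in \eqref{eq:I1} is at most
\begin{equation}\label{eq:gain}
 -2\tau|E|-(n-2+2\lambda\gamma-2\lambda^2)\mathcal E.
\end{equation}

For the last term in \eqref{eq:I1}, note that $e\cdot Z=\nabla t\cdot\nabla\zeta+\lambda t\zeta$. In $B$ we have $\Delta\zeta=(1-\tau)(1-m)-\chi_E$, so
\[
 \int_B\nabla t\cdot\nabla\zeta=-\int_B(t-c)\Delta\zeta\le\int_E(t-c).
\]
Also $\beta\chi_\Om=\beta\chi_B+\beta\Delta\zeta$. Hence
\begin{equation}\label{eq:last}
\begin{split}
 \int(\tau c\chi_B-\beta\chi_\Om)\,e\cdot Z\le{}&\tau c\int_E(t-c)-\beta\int_\Om\nabla t\cdot\nabla\zeta\\
 &+\lambda(\tau c-\beta)\int_Bt\zeta-\lambda\beta\int t\zeta\Delta\zeta.
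\end{split}
\end{equation}

\emph{Step 4: Estimating the remainders.}
Combining \eqref{eq:split}--\eqref{eq:last}, we arrive at
\[
 \mathcal Q\le-(n-2+2\lambda\gamma-2\lambda^2)\mathcal E+T_1+T_2+T_3,
\]
where
\begin{align*}
 T_1&=\int_E\Bigl[2\tau\bigl(\Div P-1-\mu\,x\cdot P+\mu c(t-c)\bigr)
 +\mu\tau^2|P|^2+2\mu\tau P\cdot Z\Bigr],\\
 T_2&=\mu\int_B\bigl[2\lambda(\tau c-\beta)t\zeta-(\tau c-\beta)^2\bigr],\\
 T_3&=-2\mu\beta\left(\int_\Om\bigl[(c-t)_++\nabla t\cdot\nabla\zeta\bigr]
 +\lambda\int t\zeta\Delta\zeta\right).
\end{align*}
Lemma~\ref{lem:cap}, the inequality $\tau\ge\tau^2$ and \eqref{eq:poincare} give
\[
 T_1\le\int_E\bigl[-(\mu+\gamma)\tau^2|P|^2+2\mu\tau P\cdot Z\bigr]
 \le\frac{\mu^2}{\mu+\gamma}\int|Z|^2
 \le\frac{\mu^2}{\mu+\gamma}\Bigl(1+\frac{\lambda^2}n\Bigr)\mathcal E.
\]
Completing the square gives $T_2\le\mu\lambda^2\int\zeta^2\le\mu\lambda^2\mathcal E/n$. Next, $t^2+|\nabla t|^2=1$ implies $|\nabla(t\zeta)|^2\le|\nabla\zeta|^2+\zeta^2$, and so
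\[
 \lambda\left|\int t\zeta\Delta\zeta\right|
 =\lambda\left|\int\nabla(t\zeta)\cdot\nabla\zeta\right|
 \le\frac25\sqrt{1+\frac1n}\;\mathcal E\le\frac12\mathcal E.
\]
If $\beta>0$, then $\zeta=w_B-w_\Om$ and Lemma~\ref{lem:moment} yields $T_3\le0$. If $\beta=0$, then $T_3=0$.

\emph{Step 5: The constant.}
Since $\mu-\gamma=n-2$, we have $\mu^2/(\mu+\gamma)=n-2+\gamma^2/(\mu+\gamma)$. Thus $\mathcal Q\le-C\mathcal E$, where
\[
 C=\frac45\gamma-\frac8{25}-\frac{\gamma^2}{\mu+\gamma}
 -\frac4{25n}\Bigl(\frac{\mu^2}{\mu+\gamma}+\mu\Bigr).
\]
Recall that $\gamma\ge2$. If $n=2$, then $\mu=\gamma$ and $C=\frac9{50}\gamma-\frac8{25}\ge\frac1{25}$. If $n\ge3$, then
\[
 \frac{\gamma^2}{\mu+\gamma}\le\frac{\gamma^2}{2\gamma+1}\le\frac\gamma2-\frac15,\qquad
 \frac1n\Bigl(\frac{\mu^2}{\mu+\gamma}+\mu\Bigr)\le\frac{2(\gamma+n-2)}n\le\gamma,
\]
and hence $C\ge\frac7{50}\gamma-\frac3{25}\ge\frac4{25}$.
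\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $p$ as in Lemma~\ref{lem:center}, so that $U=Y-\nabla\zeta$ has mean zero on $\Om$. Let
\[
 W=Y-Z-a=U-\lambda\zeta x-a,
\]
with $a\in\R^{n+1}$ chosen so that $\int_\Om W=0$. Using $\int_\Om a\cdot U=0$ and $x\cdot\nabla\zeta=0$, we get
\begin{align*}
 \int_\Om|W|^2\ge\int_\Om\bigl(2W\cdot U-|U|^2\bigr)
 &=\int_\Om\bigl(|U|^2-2\lambda\zeta\,x\cdot U\bigr)\\
 &=\int_\Om\bigl(|Y|^2-2Y\cdot Z+|\nabla\zeta|^2\bigr).
\end{align*}
Proposition~\ref{prop:energy} now gives
\[
 \sum_{i=1}^{n+1}\int_\Om\bigl(|\nabla W_i|^2-\mu W_i^2\bigr)
 \le\mathcal Q\le-\frac1{25}\int|\nabla\zeta|^2.
\]
If $\zeta\not\equiv0$, some component $W_i$ is a nonzero function of mean zero whose Rayleigh quotient is less than $\mu$. By \eqref{eq:rayleigh}, $\mu_2(\Om)<\mu_2(B)$.

If $\zeta\equiv0$, then \eqref{eq:set} forces $\tau=1$ and $|E|=0$. The open sets $\Om$ and $B$ then agree almost everywhere, so they have the same closure. A Lipschitz domain is the interior of its closure, and therefore $\Om=B$. This proves both the inequality and the equality statement.
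\end{proof}

\begin{remark}
The trial functions belong to $H^1(\Sn)$. The inequality therefore holds for every nonempty open set of at most half volume, with $\mu_2$ defined by \eqref{eq:rayleigh}, and it is strict unless the set agrees with a geodesic ball almost everywhere. The proof does not apply to densities, for which \eqref{eq:set} fails. This is consistent with the computations in \cite{BMN,Martinet}.
\end{remark}

\section{Star-shaped counterexamples above half volume}\label{sec:counter}

We now prove Theorem~\ref{thm:counter}. We keep the northern hemisphere and a fraction $\rho$ of the southern meridians, chosen so that little angular conductivity is lost. The eigenvalue is then bounded below through a one-dimensional problem, which we compare with the cap.

We retain the coordinates $r,\theta,t$; the other notation of Sections~\ref{sec:prelim} and \ref{sec:main} is no longer in force. Fix $n\ge3$ and $1/2<m<1$, and put
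\[
 N=n-1,\qquad\rho=2m-1,\qquad\sigma=1-\rho,\qquad b=\frac{N\sigma}{N-\rho}.
\]
Then $N-b=N(N-1)/(N-\rho)>0$.

\subsection{Perforated cross-sections}

The following lemma transfers the coated-ball construction of \cite{HS} to $\SN$.

\begin{lemma}\label{lem:perforated}
There are sets $K_j\subset\SN$, each a finite union of disjoint closed geodesic balls, such that the domains $\omega_j=\SN\setminus K_j$ satisfy
\[
 \chi_{\omega_j}\overset{*}{\rightharpoonup}\rho\quad\text{in }L^\infty(\SN),\qquad
 \liminf_{j\to\infty}\mu_2(\omega_j)\ge N-b.
\]
\end{lemma}

\begin{proof}
By Vitali's theorem, there are finitely many disjoint closed balls $D_{j,i}$, of radii at most $1/j$, that cover $\SN$ up to a set of measure at most $1/j$. Let $K_j$ be the union of the concentric closed balls whose radii are smaller by the factor $\sigma^{1/N}$. Since $N\ge2$, the set $\omega_j$ is connected. It occupies a fraction $\rho+o(1)$ of each $D_{j,i}$, uniformly in $i$, which proves the first assertion.

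Consider the Euclidean shell $S=\{\sigma^{1/N}<|y|<1\}\subset\R^N$. For $q\in\R^N$, the function
\[
 \psi(y)=\frac{N-1}{N-\rho}\Bigl(1+\frac\sigma{(N-1)|y|^N}\Bigr)q\cdot y
\]
is harmonic in $S$ and has zero normal derivative on the inner sphere. On the outer sphere, $\psi=q\cdot y$ and $\partial_\nu\psi=A\,q\cdot y$, where $A=\rho(N-1)/(N-\rho)$. For every $H^1$ function $v$ on the unit ball, Green's formula gives
\begin{equation}\label{eq:cell}
 \int_S|\nabla v|^2\ge\int_S\bigl(2\nabla\psi\cdot\nabla v-|\nabla\psi|^2\bigr)
 =A\int_{|y|<1}\bigl(2q\cdot\nabla v-|q|^2\bigr).
\end{equation}
By scaling, the same inequality holds on balls of any radius.

Pass to a subsequence along which $\mu_2(\omega_j)$ tends to its lower limit $L$, which we may assume finite. Let $v_j$ be corresponding $L^2$-normalized eigenfunctions. Extend $v_j$ into each hole by subtracting its mean over the surrounding shell, applying a rescaled fixed extension operator for $S$, and restoring the mean, as in \cite[Lemma~4.1]{HLWZ}. The shells are disjoint, so the Poincar\'e inequality on $S$ shows that the extensions are bounded in $H^1(\SN)$. Along a further subsequence they converge weakly in $H^1$ and strongly in $L^2$ to a function $v$ with $\int_{\SN}v=0$ and $\rho\int_{\SN}v^2=1$.

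Let $\Xi$ be a smooth vector field on $\SN$. Apply \eqref{eq:cell} in normal coordinates on each $D_{j,i}$, taking for $q$ the value of $\Xi$ at the center, and sum over $i$. The distortion of the metric, the oscillation of $\Xi$ on each ball and the measure of the uncovered set all tend to zero, while $\|\nabla v_j\|_{L^2(\SN)}$ stays bounded. Therefore
\[
 L\ge A\int_{\SN}\bigl(2\Xi\cdot\nabla v-|\Xi|^2\bigr).
\]
Letting $\Xi\to\nabla v$ in $L^2$ and using $\mu_2(\SN)=N$, we obtain $L\ge AN/\rho=N-b$.
\end{proof}

\subsection{The limiting radial problem}

Define
\[
 (\varrho(r),\alpha(r))=
 \begin{cases}
  (1,N),&0<r<\pi/2,\\
  (\rho,N-b),&\pi/2<r<\pi,
 \end{cases}
\]
and
\begin{equation}\label{eq:Lambda}
 \Lambda=\inf_g\frac{\int_0^\pi\bigl(g'^2+\alpha g^2\sin^{-2}r\bigr)\varrho\sin^Nr\dd r}
 {\int_0^\pi g^2\varrho\sin^Nr\dd r},
\end{equation}
where $g$ runs over the nonzero functions in $H^1_{\rm loc}(0,\pi)$ with finite numerator.

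The first Dirichlet eigenvalue of a hemisphere of $\Sn$ is $n$. Hence, for $v$ of finite energy,
\begin{equation}\label{eq:dirichlet}
 \int_{\mathcal I}v'^2\sin^Nr\dd r\ge n\int_{\mathcal I}v^2\sin^Nr\dd r
 \qquad\text{if }v(\pi/2)=0.
\end{equation}
Here $\mathcal I=(0,\pi/2)$ or $\mathcal I=(\pi/2,T)$ with $T\le\pi$; when $T<\pi$, extend $v$ by the constant $v(T)$.

\begin{lemma}\label{lem:limit}
The Lipschitz domains
\[
 \Om_j=\{r<\pi/2\}\cup\{\pi/2\le r<\pi-1/j,\ \theta\in\omega_j\}
\]
satisfy $\chi_{\Om_j}\overset{*}{\rightharpoonup}\varrho$ in $L^\infty(\Sn)$ and $\liminf_j\mu_2(\Om_j)\ge\min\{n,\Lambda\}$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:perforated}. For the second, assume that $\mu_2(\Om_j)\to L<\infty$ along a subsequence. In the span of the first two eigenfunctions choose $u_j$ such that
\[
 \int_{\Om_j}u_j^2=1,\qquad\int_{\omega_j}u_j(\pi/2,\theta)\dd\theta=0.
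\]
Its energy is at most $\mu_2(\Om_j)$. Let $S_j(r)$ be the cross-section of $\Om_j$, equal to $\SN$ for $r<\pi/2$ and to $\omega_j$ for $r>\pi/2$. Let $a_j(r)$ be the average of $u_j(r,\cdot)$ over $S_j(r)$, and let $g_j(r)$ be the root mean square of $u_j(r,\cdot)-a_j(r)$ there. Put $p_j=|S_j(r)|\sin^Nr$ and $\alpha_j=\mu_2(S_j(r))$. Orthogonality, the Cauchy--Schwarz inequality and the Poincar\'e inequality on each cross-section give
\begin{equation}\label{eq:slices}
\begin{gathered}
 \int_0^{\pi-1/j}(a_j^2+g_j^2)p_j\dd r=1,\\
 \int_0^{\pi-1/j}\Bigl(a_j'^2+g_j'^2+\frac{\alpha_jg_j^2}{\sin^2r}\Bigr)p_j\dd r\le\mu_2(\Om_j).
\end{gathered}
\end{equation}
The derivatives are taken separately on the two sides of $\pi/2$.

The functions $u_j$ are bounded in $H^1$ of the northern hemisphere. After passing to a subsequence, their traces on the equator converge strongly in $L^2(\SN)$. Since $\chi_{\omega_j}\overset{*}{\rightharpoonup}\rho$, the averages of these traces and of their squares have the same limits over $\omega_j$ as over $\SN$. Thus the jumps of $a_j$ and $g_j$ at $\pi/2$ tend to zero. We have $a_j(\pi/2+)=0$, and so $a_j(\pi/2-)\to0$. Applying \eqref{eq:dirichlet} to $a_j$ in the south and to $a_j-a_j(\pi/2-)$ in the north yields
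\begin{equation}\label{eq:means}
 \int_0^{\pi-1/j}a_j'^2p_j\dd r\ge n\int_0^{\pi-1/j}a_j^2p_j\dd r-o(1).
\end{equation}

By \eqref{eq:slices}, a subsequence of $g_j$ converges weakly in $H^1$ and uniformly on $(\varepsilon,\pi/2)$ and on $(\pi/2,\pi-\varepsilon)$, for each $\varepsilon>0$. The limit $g$ has no jump, so $g\in H^1_{\rm loc}(0,\pi)$. The $\alpha_j$ have a common positive lower bound. Hence the integral of $g_j^2p_j$ over $\{\sin r<\varepsilon\}$ is $O(\varepsilon^2)$, uniformly in $j$, and
\[
 M:=|\SN|\int_0^\pi g^2\varrho\sin^Nr\dd r=\lim_j\int_0^{\pi-1/j}g_j^2p_j\dd r\in[0,1].
\]
Lower semicontinuity in \eqref{eq:slices}, together with \eqref{eq:means} and Lemma~\ref{lem:perforated}, gives $L\ge n(1-M)+\Lambda M$.
\end{proof}

For $\vartheta>0$, introduce the increasing function $\delta(\vartheta)=(n+1)\vartheta/(n+\vartheta)$.

\begin{lemma}\label{lem:lower}
Suppose that
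\begin{equation}\label{eq:conditions}
 \delta(\vartheta)\le b,\qquad\vartheta\bigl[N-1+\rho(N-2+\rho)\bigr]\ge N\rho\sigma.
\end{equation}
Then $\Lambda\ge n-\delta(\vartheta)$.
\end{lemma}

\begin{proof}
Write $\delta=\delta(\vartheta)$. For an admissible $g$, set $h=g/\sin r$ and $h_0=h(\pi/2)$. Let $\mathcal I$ be either half of $(0,\pi)$. Since $\sin r\,\theta_1$ is a Neumann eigenfunction of each hemisphere with eigenvalue $n$, the integral
\[
 \int_{\mathcal I}\bigl(g'^2+Ng^2\sin^{-2}r-ng^2\bigr)\sin^Nr\dd r
\]
does not change when $g$ is replaced by $g-h_0\sin r$. By \eqref{eq:dirichlet}, it is therefore at least $N\int_{\mathcal I}(h-h_0)^2\sin^Nr\dd r$. Let $\mathcal D$ be the numerator in \eqref{eq:Lambda} minus $n-\delta$ times the denominator. Then
\begin{align*}
 \mathcal D\ge{}&\int_0^{\pi/2}\bigl[N(h-h_0)^2+\delta\sin^2r\,h^2\bigr]\sin^Nr\dd r\\
 &+\rho\int_{\pi/2}^\pi\bigl[N(h-h_0)^2-(b-\delta\sin^2r)h^2\bigr]\sin^Nr\dd r.
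\end{align*}
For $s>-N$ one has $N(h-h_0)^2+sh^2\ge Nsh_0^2/(N+s)$. Since $0<\delta\le b<N$, the two brackets are bounded below by
\[
 Nh_0^2\,\frac{\delta\sin^2r}{N+\delta}\qquad\text{and}\qquad
 -Nh_0^2\,\frac{b-\delta\sin^2r}{N-b},
\]
respectively. Put $I=\int_0^{\pi/2}\sin^Nr\dd r$. The average of $\sin^2r$ with weight $\sin^Nr$ on either half is $n/(n+1)$. Hence, with $\bar\delta=n\delta/(n+1)$,
\[
 \mathcal D\ge NIh_0^2\left[\frac{\bar\delta}{N+\delta}-\rho\,\frac{b-\bar\delta}{N-b}\right].
\]
The definition of $\delta$ gives $\bar\delta/(N+\delta)=\vartheta/(N+2\vartheta)$, and in particular $\bar\delta\ge N\vartheta/(N+2\vartheta)$. The last bracket is thus at least
\[
 \frac\vartheta{N+2\vartheta}-\frac\rho{N-1}\Bigl(\sigma-\frac{(N-\rho)\vartheta}{N+2\vartheta}\Bigr)
 =\frac{\vartheta[N-1+\rho(N-2+\rho)]-N\rho\sigma}{(N-1)(N+2\vartheta)}\ge0.\qedhere
\]
\end{proof}

\subsection{Comparison with the cap of equal volume}

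\begin{lemma}\label{lem:largecap}
If $m_n\le m<1$ and $B$ is a cap of volume $m|\Sn|$, then $\mu_2(B)<\min\{n,\Lambda\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: An upper bound for the cap.}
Let $R>\pi/2$ be the radius of $B$, let $z=-\cos R$, and let $I$ be as above. The volume condition reads
\begin{equation}\label{eq:volume}
 \int_0^R\sin^Nr\dd r=(1+\rho)I,\qquad\text{that is,}\qquad
 \rho I=\int_0^z(1-s^2)^{n/2-1}\dd s.
\end{equation}
The function $\sin r\,\theta_1$ has mean zero on $B$ and does not satisfy the Neumann condition. Its Rayleigh quotient thus exceeds $\mu_2(B)$. Green's formula and the identity $(n+1)\int_0^R\sin^{n+1}r\dd r=n(1+\rho)I+z(1-z^2)^{n/2}$ give
\begin{equation}\label{eq:capupper}
 \mu_2(B)<n-\frac{z(1-z^2)^{n/2}}{\int_0^R\sin^{n+1}r\dd r}=n-\delta(\vartheta_*),
 \qquad\vartheta_*=\frac{z(1-z^2)^{n/2}}{(1+\rho)I}.
\end{equation}
Regard $\rho$ as a function of $z\in[0,1]$ through \eqref{eq:volume}. The function $\rho^2+(1-z^2)^{n/2}$ equals $1$ at both endpoints and has derivative
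\[
 z(1-z^2)^{n/2-1}\Bigl(\frac{2\rho}{Iz}-n\Bigr).
\]
Since $\rho/z$ is decreasing, this function first increases and then decreases. Thus $(1-z^2)^{n/2}\ge1-\rho^2$. As $\rho I\le z$, we obtain
\begin{equation}\label{eq:thetastar}
 \vartheta_*\ge z\sigma/I\ge\rho\sigma.
\end{equation}
By \eqref{eq:capupper} and Lemma~\ref{lem:lower}, it remains to find $\vartheta\in(0,\vartheta_*]$ satisfying \eqref{eq:conditions}.

\emph{Step 2: The case $n\ge4$.}
Take $\vartheta=\rho\sigma$. Then
\[
 \delta(\vartheta)\le(1+1/n)\rho\sigma\le(1+\rho/N)\sigma\le b.
\]
The second condition in \eqref{eq:conditions} becomes $\rho(n-3+\rho)\ge1$, which is equivalent to $m\ge m_n$.

\emph{Step 3: The case $n=3$.}
Here $I=\pi/4$ and $\rho=\frac2\pi(\arcsin z+z\sqrt{1-z^2})$. At $z=4/5$ this expression is less than $\frac2\pi(0.93+0.48)<0.9$. Since $m\ge m_3$ means $\rho\ge0.9$, we have $z>4/5>I$, and \eqref{eq:thetastar} allows the choice $\vartheta=\sigma$. The conditions \eqref{eq:conditions} become $4\sigma/(3+\sigma)\le2\sigma/(1+\sigma)$ and $1+\rho^2\ge2\rho$. Both hold.
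\end{proof}

\subsection{Construction of the counterexample}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Lemmas~\ref{lem:limit} and \ref{lem:largecap} give $\liminf_j\mu_2(\Om_j)>\mu_2(B)$. We modify $\Om_j$ to make it a smooth radial graph of the prescribed volume.

\emph{Step 1: Smoothing.}
Let $D$ be a Lipschitz domain, and let $\Phi_k:D\to D_k$ be uniformly bi-Lipschitz maps whose pulled-back metrics converge almost everywhere to the round metric. Then
\begin{equation}\label{eq:lsc}
 \liminf_k\mu_2(D_k)\ge\mu_2(D).
\end{equation}
Indeed, along a subsequence realizing a finite lower limit, the pullbacks of normalized eigenfunctions are bounded in $H^1(D)$. A further subsequence converges weakly in $H^1$ and strongly in $L^2$. The limit has mean zero and norm one, and its energy does not exceed the lower limit.

Fix $j$. Choose a smooth vector field on $\SN$ that, near the boundary of each ball of $K_j$, is the unit radial field pointing away from the center of that ball. Let $\phi_s$ be its flow. The maps
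\[
 (r,\theta)\longmapsto\bigl(r,\phi_{\varepsilon(r-\pi/2)_+}(\theta)\bigr)
\]
have bi-Lipschitz constants tending to $1$ on $\Om_j$ as $\varepsilon\downarrow0$. For small $\varepsilon$, the image of $\Om_j$ is $\{r<\mathcal R(\theta)\}$, where
\[
 \mathcal R(\theta)=\min\bigl\{\pi-1/j,\ \pi/2+\varepsilon^{-1}\dist(\theta,K_j)\bigr\}
\]
is Lipschitz. Next choose smooth functions $\mathcal R_k\to\mathcal R$ uniformly, with gradients that are uniformly bounded and converge almost everywhere. Then \eqref{eq:lsc} applies to the maps $(r,\theta)\mapsto(r\mathcal R_k(\theta)/\mathcal R(\theta),\theta)$. Taking first $\varepsilon$ small and then $k$ large, we obtain a domain $\Om_j'$, bounded by a smooth radial graph, with
\[
 |\Om_j'\mathbin{\triangle}\Om_j|\le1/j,\qquad\mu_2(\Om_j')\ge\mu_2(\Om_j)-1/j.
\]

\emph{Step 2: Adjusting the volume.}
Let $\Theta_s$ be the flow of the smooth vector field $-\nabla t=\sin r\,\partial_r$ on $\Sn$, and let $\mathcal J_s$ be its Jacobian. This flow takes smooth radial graphs to smooth radial graphs. For each fixed $s$,
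\[
 |\Theta_s(\Om_j')|\longrightarrow V(s):=\int\varrho\,\mathcal J_s,\qquad
 V(0)=m|\Sn|,\qquad V'(0)=n\int\varrho\,t>0,
\]
where the last inequality uses $\rho<1$. The intermediate value theorem gives numbers $s_j\to0$ such that $|\Theta_{s_j}(\Om_j')|=m|\Sn|$ for all large $j$. Since $\Theta_{s_j}$ tends to the identity in $C^1(\Sn)$, the min--max principle yields
\[
 \mu_2(\Theta_{s_j}(\Om_j'))=(1+o(1))\,\mu_2(\Om_j').
\]
For large $j$, the domain $\Om=\Theta_{s_j}(\Om_j')$ therefore satisfies $\mu_2(\Om)>\mu_2(B)$. The bound on the reciprocal sum follows because $\mu_k(\Om)\ge\mu_2(\Om)$ for $k\ge2$.
\end{proof}

\end{document}
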